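\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\sech}{sech}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Instantons and the Yamabe Invariant]{Invariant Instantons and the Yamabe Invariant of Spherical Space Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Schoen's conjecture that the round metric achieves the Yamabe invariant of $S^3/\Gamma$, and we show that only round conformal classes achieve it. This covers all lens spaces. The known proofs construct equivariant Poincar\'e-Einstein fillings. We use instead a $\Gamma$-invariant instanton of charge one on $\R\times S^3$. Its harmonic spinor yields a test function, and a mod $2$ degree argument selects a conformal factor for which the resulting bound is sharp.
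\end{abstract}

\maketitle

\section{Introduction}

The Yamabe invariant $\sigma(M)$ of a closed three-manifold is the supremum, over all conformal classes, of the Yamabe constants
\[
Y(M,[h])=\inf_{\varphi\neq 0}\frac{Q_h(\varphi)}{\|\varphi\|_{L^6}^2},
\qquad Q_h(\varphi)=\int_M 8|\nabla \varphi|^2+R_h\varphi^2\,dv_h
\]
(cf.\ \cite{LP}). Positive values are hard to compute, because an upper bound calls for a good test function in every conformal class. It is classical that $\sigma(S^3)=6\omega_3^{2/3}$, where $\omega_3=2\pi^2$, and Bray-Neves \cite{BN} found $\sigma(\mathbb{RP}^3)$ by inverse mean curvature flow. Schoen predicted the value for every quotient of the sphere.

\begin{conj}[Schoen \cite{Schoen}]
If $\Gamma\subset SO(4)$ has order $p$ and acts freely on $S^3$, then $\sigma(S^3/\Gamma)=p^{-2/3}\sigma(S^3)$.
\end{conj}

The conjecture was settled recently. Mazurowski-Wang-Yao-Zhou \cite{MWYZ} present a proof for lens spaces, including the case of equality, and Loren \cite{Loren} proves it for all $\Gamma$. This paper gives a simpler proof of both results.

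\begin{theorem}\label{main}
Let $\Gamma\subset SO(4)$ be a group of finite order $p\ge 2$ acting freely on $S^3$, and let $M=S^3/\Gamma$. Every metric $h$ on $M$ satisfies
\[
Y(M,[h])\le \Lambda:=p^{-2/3}\sigma(S^3).
\]
Equality holds if and only if $[h]$ is round, that is, contains a metric of constant positive sectional curvature. In particular $\sigma(M)=\Lambda$, and $\sigma(L(p,q))=p^{-2/3}\sigma(S^3)$.
\end{theorem}

Both \cite{MWYZ} and \cite{Loren} fill $(S^3,[h])$ with an equivariant Poincar\'e-Einstein metric and then use the test function of Li-Qing-Shi \cite{LQS}. To construct the filling they need a Liouville theorem, a blow-up analysis based on Chang-Ge \cite{CG}, the deformation theory of possibly degenerate Einstein metrics, and the connectedness of the space of positive scalar curvature metrics, which comes from Ricci flow \cite{Marques,BK}. We need none of these. We keep their idea of continuing a four-dimensional object from the round case by a mod $2$ degree, but our object is an instanton, and the analysis it requires is textbook material.

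\subsection*{AI Disclosure}
The proofs and the text of this paper were produced by an AI system.

\subsection{Instantons and the Yamabe Invariant}
Let $g$ be a metric of positive scalar curvature on $M$, and suppose that $\R\times(S^3,g)$ carries a $\Gamma$-invariant $SU(2)$ instanton of charge one. Integrating its energy density along $\R$ gives a function $\rho$ on $M$, which we normalize to have integral $\omega_3/p$. The index theorem provides a harmonic spinor, and from it we obtain a function $f\neq0$ on $M$ with
\begin{equation}\label{intro}
\int_M 6|\nabla f|^2+R_gf^2\,dv_g\le \int_M 6\rho^{2/3}f^2\,dv_g\le \Lambda\|f\|_{L^6}^2 .
\end{equation}
The constant $\Lambda$ is the desired one, but the gradient term has coefficient $6$ instead of $8$.

Bounding a positive Yamabe invariant by the index of a twisted Dirac operator is an idea of Gursky-LeBrun \cite{GL}, who used line bundles on four-manifolds. A sharp inequality between Yang-Mills energy and the four-dimensional Yamabe constant, obtained from a refined Kato inequality, appears in Gursky-Kelleher-Streets \cite{GKS}.

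\subsection{Choosing the Conformal Factor}
To repair the coefficient in \eqref{intro}, write
\[
6|\nabla f|^2+R_gf^2=\tfrac34\big(8|\nabla f|^2+R_gf^2\big)+\tfrac14R_gf^2 .
\]
If $R_g\ge 6\rho^{2/3}$ pointwise, the last term absorbs a quarter of the middle integral in \eqref{intro}, and $Y(M,[g])\le\Lambda$ follows. If $Y(M,[g])>\Lambda$, then for a \emph{given} energy distribution this pointwise inequality can be arranged by a conformal change. Changing the metric also changes the instanton, so we solve for the two together, after a smoothing. This is a balancing argument in the spirit of Hersch \cite{Hersch}.

The compactness needed for the degree argument comes from counting: bubbling would occur at $p\ge2$ points at once, and there is only enough energy for one. Compactness below the bubbling threshold was exploited by Fintushel-Stern \cite{FS}, and instantons on $\R\times L(p,q)$ were studied by Austin \cite{Austin} and Furuta \cite{Furuta}.

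\subsection{Organization}
Part 1 proves \eqref{intro}. Part 2 constructs an invariant instanton for a metric which is allowed to depend on that instanton. Part 3 combines the two to prove Theorem \ref{main}.

\part{A Spectral Estimate for Instantons}

\section{Statement and outline}

We identify metrics and functions on $M$ with their lifts to $S^3$. The round metric is $g_0$, and $\Met(M)$ is the space of smooth metrics with the $C^\infty$ topology.

Let $X=\R\times S^3$. A \emph{$g$-instanton} is a connection $A$ on the $SU(2)$-bundle $E=X\times\mathbb C^2$ whose curvature $F_A$ is square integrable and anti-self-dual for $dt^2+g$. We use the norms $|\xi|^2=-\tr\xi^2$ on $\su$ and $|F|^2=\sum_{i<j}|F_{ij}|^2$. The energy density of an instanton is then
\[
|F_A|^2\,dt\,dv_g=\tr(F_A\wedge F_A),
\]
and its \emph{charge} is its total energy divided by $8\pi^2$. We call $A$ \emph{invariant} if $\gamma^*A$ is gauge equivalent to $A$ for every $\gamma\in\Gamma$. We will use the following standard result.

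\begin{theorem}[Exponential decay, {\cite[\S\S4.1--4.2]{Don}}]\label{decay}
Let $\mc K$ be a compact set of metrics on $S^3$. There are constants $\eps_0\in(0,8\pi^2)$, $\kappa>0$ and $C_j$ with the following property. If $g\in\mc K$ and a $g$-instanton $A$ has energy at most $\eps_0$ on $\{t>T\}$, then in some trivialization over $\{t>T+1\}$ we have $A=d+a$ with
\[
|\nabla^ja|\le C_je^{-\kappa(t-T)},\qquad j\ge0 .
\]
The same holds at the negative end. In particular, the charge is an integer.
\end{theorem}

This is usually stated for a single metric. The constants depend only on bounds for the geometry of $g$ and on the spectral gap of $*d$ on coclosed $1$-forms. Since $H^1(S^3;\R)=0$, they are uniform on $\mc K$.

For an invariant $g$-instanton $A$ of charge one, define a continuous function on $M$ by
\begin{equation}\label{rho}
\rho_A(x)=\frac14\int_\R|F_A|^2(t,x)\,dt,
\qquad\text{so that}\qquad \int_M\rho_A\,dv_g=\frac{\omega_3}{p}.
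\end{equation}

\begin{theorem}\label{spectral}
Let $g\in\Met(M)$ have $R_g>0$, and let $A$ be an invariant $g$-instanton of charge one. Then there is a nonzero $f\in H^1(M)$ with
\[
\int_M6|\nabla f|^2+R_gf^2\,dv_g\le\int_M6\rho_A^{2/3}f^2\,dv_g .
\]
\end{theorem}

The proof has two steps. A harmonic spinor gives a decaying subsolution of a Schr\"odinger equation on $X$. A sharp one-dimensional inequality then removes the variable $t$.

\section{A Differential Inequality}

In this section $g$ and $A$ are as in Theorem \ref{spectral}.

\begin{prop}\label{subsolution}
There is a continuous function $U\ge0$ on $X$, not identically zero and tending to zero as $|t|\to\infty$, which is smooth on $\{U>0\}$ and there satisfies
\begin{equation}\label{U}
6\Delta U\ge\big(R_g-4\sqrt3\,|F_A|\big)U .
\end{equation}
\end{prop}

\begin{proof}
Let $D_A$ be the Dirac operator of $X$ coupled to $(E,A)$. Since $R_g>0$, the Dirac operator of $(S^3,g)$ is invertible. By Theorem \ref{decay}, $A$ is asymptotic to the trivial connection at both ends. Hence the chiral part of $D_A$ is Fredholm on $L^2$, and its index is given by the Atiyah-Patodi-Singer formula \cite{APS}. The Pontryagin form of a product metric vanishes, and the $\eta$-invariants of the two ends cancel, so the index is $\pm\frac1{8\pi^2}\int_X\tr(F_A\wedge F_A)=\pm1$. Thus there is a nonzero $L^2$ twisted spinor $\Psi$ with $D_A\Psi=0$. Local elliptic estimates show that $\Psi\to0$ as $|t|\to\infty$.

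In an orthonormal frame, the Lichnerowicz formula reads
\[
D_A^2=\nabla^*\nabla+\tfrac14R_g+\sum_{i<j}e_ie_j\otimes F_{ij}.
\]
Each $e_ie_j$ is unitary, and $F_{ij}\in\su$ has operator norm $|F_{ij}|/\sqrt2$. By Cauchy-Schwarz, the sum of these six terms has operator norm at most $\sqrt3\,|F_A|$. Therefore
\[
\tfrac12\Delta|\Psi|^2\ge|\nabla\Psi|^2+\big(\tfrac14R_g-\sqrt3\,|F_A|\big)|\Psi|^2 .
\]

Next we recall the refined Kato inequality \cite{CGH,Feehan}. At a point where $\Psi\ne0$, choose the frame so that $\nabla|\Psi|$ is a multiple of $e_1$. The equation $D_A\Psi=0$ gives $|\nabla_1\Psi|^2\le3\sum_{i>1}|\nabla_i\Psi|^2$, and so $|\nabla\Psi|^2\ge\frac43|\nabla_1\Psi|^2\ge\frac43|\nabla|\Psi||^2$. It follows that
\[
|\Psi|\Delta|\Psi|-\tfrac13|\nabla|\Psi||^2\ge\big(\tfrac14R_g-\sqrt3\,|F_A|\big)|\Psi|^2 .
\]
For $U=|\Psi|^{2/3}$, the left side equals $\frac32|\Psi|^{4/3}\Delta U$. This proves \eqref{U}.
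\end{proof}

We now use Keller's inequality \cite{Keller}: for $P\in L^2(\R)$ and $\eta\in H^1(\R)$,
\begin{equation}\label{keller}
\int_\R(\eta')^2-P\eta^2\,dt\ge-\Big(\frac3{16}\int_\R P^2\,dt\Big)^{2/3}\int_\R\eta^2\,dt .
\end{equation}
Equality holds for $P=2\sech^2t$ and $\eta=\sech t$.

\begin{proof}[Proof of Theorem \ref{spectral}]
Let $\lambda$ be the lowest eigenvalue of $-6\Delta_g+R_g-6\rho_A^{2/3}$ on $M$. Its positive eigenfunction lifts, so $\lambda$ is also the lowest eigenvalue on $S^3$. Suppose for contradiction that $\lambda>0$.

Let $\eta$ be a compactly supported Lipschitz function on $X$. On each line $\R\times\{x\}$, apply \eqref{keller} with $P=\frac2{\sqrt3}|F_A|$, for which $\frac3{16}\int P^2\,dt=\rho_A(x)$. Multiply by $6$, integrate over $S^3$, and use the definition of $\lambda$ on each slice $\{t\}\times S^3$. This gives
\[
\int_X6|\nabla\eta|^2+\big(R_g-4\sqrt3\,|F_A|\big)\eta^2\ge\lambda\int_X\eta^2 .
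\]
Take $\eta=(U-\eps)_+$, which has compact support in $\{U>0\}$. Testing \eqref{U} against $\eta$ yields
\[
\int_X6|\nabla\eta|^2+\big(R_g-4\sqrt3\,|F_A|\big)(\eta+\eps)\eta\le0 .
\]
Since $R_g>0$, the last two inequalities imply $\lambda\|\eta\|_{L^2}^2\le4\sqrt3\,\eps\|F_A\|_{L^2}\|\eta\|_{L^2}$. Hence $\|(U-\eps)_+\|_{L^2}\le C\eps$ for all $\eps>0$. This forces $U\equiv0$, a contradiction.
\end{proof}

\begin{rem}
For $g_0$ and the basic instanton one has $|F_A|=\sqrt3\sech^2t$ and $\rho_A\equiv1$. Then $U=\sech t$ gives equality in \eqref{U}, and $f\equiv1$ gives equality in Theorem \ref{spectral}.
\end{rem}

\part{The existence of invariant instantons}

\section{Preliminaries for invariant instantons}

Fix a metric $h$ on $M$ and let $\mu=dv_h$. From now on, $L^q$ norms on $M$ are taken with respect to $\mu$. Define
\[
\mc V=\{V\in L^{3/2}(M): V\ge0,\ \|V\|_{L^{3/2}}\le\Lambda\},
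\]
with the weak topology. This space is compact and metrizable. The \emph{potential} of an invariant $g$-instanton of charge one is
\begin{equation}\label{potential}
V_A=6\Big(\rho_A\,\frac{dv_g}{d\mu}\Big)^{2/3}.
\end{equation}
By \eqref{rho} we have $\|V_A\|_{L^{3/2}}=6(\omega_3/p)^{2/3}=\Lambda$, so $V_A\in\mc V$. The goal of Part 2 is the following.

\begin{theorem}\label{existence}
Let $G\colon\mc V\to\Met(M)$ be continuous. Then there are $V\in\mc V$ and an invariant $G(V)$-instanton $A$ of charge one with $V_A=V$.
\end{theorem}

Let $\mc K$ be the closed convex hull of $G(\mc V)\cup\{g_0\}$. As the closed convex hull of a compact set in a Fr\'echet space, it is compact, and its elements are uniformly positive definite. No curvature condition on these metrics is needed in Part 2.

\subsection{The configuration space}
Regard $S^3$ as $SU(2)$, and orient $X$ so that
\[
A_0=d+(1+e^{-2t})^{-1}x^{-1}dx
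\]
is a $g_0$-instanton. This is the basic instanton on $\R^4$, pulled back by the conformal map $(t,x)\mapsto e^tx$. It has charge one.

Let $L^2_{k,\delta}$ be the Sobolev space defined using $g_0$, $A_0$ and the weight $\cosh\delta t$. Set
\[
\mc A=A_0+L^2_{3,\delta}(T^*X\otimes\su),\qquad
\mc G=\{\chi\in L^2_{4,\mathrm{loc}}(X,SU(2)): d_{A_0}\chi\in L^2_{3,\delta}\},
\]
and $\mc B=\mc A/\mc G$. Elements of $\mc A$ which are gauge equivalent lie in the same $\mc G$-orbit. Every $A\in\mc A$ satisfies $\int_X\tr(F_A\wedge F_A)=8\pi^2$. This integral would vanish for a reducible connection, because $H^1(S^3;\R)=H^2(S^3;\R)=0$, so every $A\in\mc A$ is irreducible.

We write the anti-self-duality equation as
\[
s_g(A):=\iota_{\partial_t}(F_A+*F_A)=0,
\]
where $*$ is the Hodge star of $dt^2+g$. Then $s_g$ is a section of the bundle $\mc E\to\mc B$ with fiber $L^2_{2,\delta}(X,T^*S^3\otimes\su)$, which does not depend on $g$. We use two more standard results.

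\begin{theorem}[Fredholm theory, {\cite[\S\S3.3, 4.3]{Don}}]\label{fredholm}
For small $\delta>0$, the space $\mc B$ is a smooth separable Hilbert manifold, and $s_g$ is a smooth section of $\mc E$ depending smoothly on $g$. For $g\in\mc K$, the zeros of $s_g$ are the gauge equivalence classes of $g$-instantons of charge one. The linearization of $s_g$ at a zero is induced by $d_A^+$ and is Fredholm.
\end{theorem}

Here $\delta$ must lie below the spectral gap of the Hodge-de Rham operator of $(S^3,g)$, which is uniform on $\mc K$. We fix such a $\delta$ with $\delta<\min\{1,\kappa\}$.

\begin{theorem}[Uhlenbeck compactness, {\cite{Uhl}, \cite[\S4.4]{DK}}]\label{uhlenbeck}
Let $g_n\to g$, and let $A_n$ be $g_n$-instantons of bounded energy. After passing to a subsequence and changing gauge, $A_n$ converges to a $g$-instanton $A$, smoothly on compact sets away from finitely many points $x_i$. Moreover, on compact sets the energy densities converge as measures to
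\[
|F_A|^2\,dt\,dv_g+8\pi^2\sum m_i\delta_{x_i},
\]
where the $m_i$ are positive integers.
\end{theorem}

\subsection{Symmetries}
An element of $SO(4)$ has the form $x\mapsto axb^{-1}$, and it preserves $A_0$ up to conjugation by the constant $b$. Hence $\Gamma$ acts smoothly on $\mc B$ and $\mc E$, and $s_g$ is equivariant for $g\in\mc K$. Since $\Gamma$ is finite, its fixed point set $\mc B^\Gamma$ is a closed submanifold of $\mc B$. The restriction of $s_g$ to $\mc B^\Gamma$ is a section of the invariant subbundle $\mc E^\Gamma$. Its linearization at a zero is the invariant part of the full linearization, and so it is Fredholm.

Translations in $t$ act continuously on $\mc B$. To remove this symmetry, we use the smooth function
\[
c(A)=\frac1{8\pi^2}\int_Xt\,\tr(F_A\wedge F_A)
\]
on $\mc B$. Translating $A$ by $\tau$ adds $\tau$ to $c(A)$, and $c(A_0)=0$.

\section{Compactness theorem}

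\begin{theorem}\label{compact}
The set
\[
Z=\{[A]\in\mc B^\Gamma: c(A)=0\text{ and }s_g(A)=0\text{ for some }g\in\mc K\}
\]
is compact, and $[A]\mapsto V_A$ is a continuous map from $Z$ to $\mc V$.
\end{theorem}

\begin{proof}
Take $[A_n]\in Z$ with metrics $g_n$. We may assume that $g_n\to g\in\mc K$. Let $A_n'$ be a translate of $A_n$ with energy exactly $\eps_0$ on $\{t<0\}$, and apply Theorem \ref{uhlenbeck} to obtain a limit $A'$. The energy densities are $\Gamma$-invariant, so the set $\{x_i\}$ is $\Gamma$-invariant. Since $\Gamma$ acts freely, this set is either empty or carries energy at least $8\pi^2p$. The total energy is $8\pi^2$, so it is empty.

By Theorem \ref{decay}, no energy escapes to $t=-\infty$. Thus $A'$ has energy $\eps_0$ on $\{t<0\}$. Its charge is therefore a positive integer, and it is at most one by Fatou's lemma. So no energy is lost at all, and there is a $T$ such that $A_n'$ has energy at most $\eps_0$ on $\{t>T\}$ for all large $n$.

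Theorem \ref{decay} now applies uniformly at both ends. Since $\delta<\kappa$, a subsequence of the resulting connection forms converges in $L^2_{3,\delta}$ on each end. On the overlaps with a compact middle region, the transition functions relate two smoothly convergent sequences of connection forms, so they also subconverge smoothly. Hence $[A_n']\to[A']$ in $\mc B$. The numbers $c(A_n')$ converge, and they are the amounts by which we translated. It follows that $[A_n]$ converges. Its limit lies in $Z$.

Finally, $4\rho_A\,dv_g$ is the integral of $\tr(F_A\wedge F_A)$ along $\R$. It does not depend on $g$, and it depends continuously on $[A]$ in $L^1$. Since $|a^{2/3}-b^{2/3}|^{3/2}\le|a-b|$ for $a,b\ge0$, the potential $V_A$ depends continuously on $[A]$ in $L^{3/2}$.
\end{proof}

\section{Existence of invariant instantons}

We begin with the round metric.

\begin{prop}\label{round}
The section $(s_{g_0},c)$ of $\mc E^\Gamma\oplus\R$ has exactly one zero in $\mc B^\Gamma$, namely $[A_0]$. Its linearization there is an isomorphism.
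\end{prop}

\begin{proof}
By conformal invariance and the removable singularity theorem \cite{Uhl}, a $g_0$-instanton of charge one extends to $S^4$. By Atiyah-Hitchin-Singer \cite{AHS} (see also \cite[\S3.4]{DK}), it is then gauge equivalent to the pullback of the basic instanton on $\R^4$ by a map $y\mapsto\lambda(y-y_0)$. The point $y_0$ is the unique maximum of the Euclidean energy density, so invariance forces $y_0=0$. Thus the zeros of $s_{g_0}$ in $\mc B^\Gamma$ are the translates of $A_0$ in $t$, and only $A_0$ has $c=0$.

An element of the cokernel of $d_{A_0}^+$ is an $\su$-valued self-dual form $\omega$ with $d_{A_0}^*\omega=0$ and, by elliptic estimates, $|\omega|=O(e^{\delta|t|})$. The round cylinder is conformally flat with scalar curvature $6$, and $F_{A_0}^+=0$. So the Weitzenb\"ock formula gives $\nabla^*\nabla\omega+2\omega=0$, whence $\Delta|\omega|^2\ge4|\omega|^2$. Since $\delta<1$, the maximum principle shows that $|\omega|^2\le\eps\cosh2t$ for every $\eps>0$. Hence $d_{A_0}^+$ is surjective, and by averaging so is its invariant part.

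Near $[A_0]$, the zero set of $s_{g_0}$ in $\mc B^\Gamma$ is therefore a manifold whose tangent space is the kernel of the linearization. This manifold is the smooth curve of translates of $A_0$, and $c$ is a coordinate along it. The result follows.
\end{proof}

We use the homotopy invariance of Smale's mod $2$ degree \cite{Smale} in the following form.

\begin{lem}\label{parity}
Let $s^\theta$, $\theta\in[0,1]$, be a smooth family of sections of a Hilbert bundle over a separable Hilbert manifold, with Fredholm linearization at every zero. Assume that $\{(x,\theta):s^\theta(x)=0\}$ is compact. If $s^0$ has exactly one zero, and its linearization there is an isomorphism, then $s^1$ has a zero.
\end{lem}

\begin{proof}
Suppose not. The index is locally constant on the zero set, so we may discard the part where it is nonzero. Fredholm maps are locally proper, so the remaining part has a neighborhood in which small perturbations of finite rank still have a compact zero set. Choose finitely many sections, supported in this neighborhood and in $\{0<\theta<1\}$, which span the cokernels along the zero set. By Sard's theorem, adding a small generic linear combination of them makes the zero set a compact $1$-manifold with exactly one boundary point. This is impossible.
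\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
We first approximate the continuous map $[A]\mapsto G(V_A)$ on $Z$ by smooth maps. Fix a distance function on $\mc B^\Gamma$ and an integer $n$. Choose finitely many points $[B_i]\in Z$ and smooth functions $\beta_i\ge0$ on $\mc B^\Gamma$, with $\beta_i$ supported within distance $1/n$ of $[B_i]$, such that $\sum\beta_i\le1$ everywhere and $\sum\beta_i=1$ on $Z$. Define
\[
G_n(A)=\sum\beta_i(A)\,G(V_{B_i})+\Big(1-\sum\beta_i(A)\Big)g_0\in\mc K .
\]
By Theorem \ref{compact}, $G_n(A)\to G(V_A)$ uniformly on $Z$.

Now consider the sections
\[
s^\theta(A)=\big(s_{(1-\theta)g_0+\theta G_n(A)}(A),\ c(A)\big)
\]
over $\mc B^\Gamma$. The dependence of the metric on $A$ changes the linearization by an operator of finite rank, so the linearization is Fredholm at every zero. The zero set of the family is a closed subset of $Z\times[0,1]$, and so it is compact. By Proposition \ref{round} and Lemma \ref{parity}, there is a $G_n(A_n)$-instanton $[A_n]\in Z$.

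A subsequence converges to some $[A]\in Z$, and then $G_n(A_n)\to G(V_A)$. Hence $A$ is a $G(V_A)$-instanton, and we take $V=V_A$.
\end{proof}

\part{Yamabe invariant of spherical space forms}

\section{Constructing the Test Function}

We need two facts. The first is Aubin's inequality \cite{Aubin}: on a closed Riemannian three-manifold, for each $\eps>0$ there is a $C_\eps$ with $(\sigma(S^3)-\eps)\|z\|_{L^6}^2\le8\|\nabla z\|_{L^2}^2+C_\eps\|z\|_{L^2}^2$. Consequently,
\begin{equation}\label{aubin}
8\|\nabla z_j\|_{L^2}^2\ge\sigma(S^3)\|z_j\|_{L^6}^2-o(1)\qquad\text{whenever }z_j\wto0\text{ in }H^1 .
\end{equation}
The second is the numerical inequality
\begin{equation}\label{gap}
\Lambda\le2^{-2/3}\sigma(S^3)<\tfrac34\sigma(S^3).
\end{equation}

We construct the test function for a whole family of metrics. The constant family gives the inequality in Theorem \ref{main}, and a nonconstant family will give the rigidity.

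\begin{theorem}\label{test}
Let $V\mapsto h_V$ be a continuous map from $\mc V$ to $\Met(M)$ with $dv_{h_V}=\mu$ for all $V$. Then there are $V\in\mc V$ and a nonzero $\varphi\in H^1(M)$ with
\[
Q_{h_V}(\varphi)\le\int_MV\varphi^2\,d\mu .
\]
\end{theorem}

\begin{proof}
Suppose to the contrary that
\begin{equation}\label{contrary}
Q_{h_V}(\varphi)>\int_MV\varphi^2\,d\mu\qquad\text{for all }V\in\mc V\text{ and all }\varphi\ne0 .
\end{equation}

\medskip\noindent{\bf Step 1.} {\it The conformal factor.}
For smooth $W\in\mc V$, the operator $-8\Delta_{h_W}+R_{h_W}-W$ is positive definite by \eqref{contrary}. Hence the equation
\[
(-8\Delta_{h_W}+R_{h_W}-W)u_W=1
\]
has a unique solution, which is smooth and positive. The metric $g_W=u_W^4h_W$ depends continuously on $W$ in the $C^\infty$ topology, and
\begin{equation}\label{scalar}
R_{g_W}=u_W^{-4}\big(W+u_W^{-1}\big)>0 .
\end{equation}

Let $S_\tau=e^{\tau\Delta_h}$ with $\tau>0$. This operator maps $\mc V$ into itself, and it sends weakly convergent sequences to smoothly convergent ones. So we can apply Theorem \ref{existence} to $G(V)=g_{S_\tau V}$. We obtain $V\in\mc V$ and, writing $W=S_\tau V$, an invariant $g_W$-instanton $A$ of charge one with $V_A=V$.

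Let $f$ be given by Theorem \ref{spectral} for $g=g_W$, and put $\varphi=u_Wf$. Since $dv_g=u_W^6\,d\mu$, conformal covariance, \eqref{scalar} and \eqref{potential} give, respectively,
\begin{gather*}
Q_g(f)=Q_{h_W}(\varphi),\qquad \int_MR_gf^2\,dv_g\ge\int_MW\varphi^2\,d\mu,\\
\int_M6\rho_A^{2/3}f^2\,dv_g=\int_MV\varphi^2\,d\mu .
\end{gather*}
The left side of the inequality in Theorem \ref{spectral} is $\frac34Q_g(f)+\frac14\int_M R_gf^2\,dv_g$. Therefore
\begin{equation}\label{key}
\frac34Q_{h_W}(\varphi)+\frac14\int_MW\varphi^2\,d\mu\le\int_MV\varphi^2\,d\mu .
\end{equation}
The conformal factor does not appear in \eqref{key}, so we need no estimates for it as $\tau\to0$.

\medskip\noindent{\bf Step 2.} {\it Removing the smoothing.}
We argue by concentration-compactness \cite{Lions}. Take $\tau_j\to0$, and let $V_j$, $W_j=S_{\tau_j}V_j$ and $\varphi_j$ satisfy \eqref{key} with $\|\varphi_j\|_{L^6}=1$. By H\"older's inequality, the right side of \eqref{key} is at most $\Lambda$. The metrics $h_{W_j}$ lie in a compact set, so $\varphi_j$ is bounded in $H^1$. After passing to a subsequence, $V_j\wto V$ in $\mc V$, and $\varphi_j\to\varphi$ weakly in $H^1$ and almost everywhere. Since $S_\tau$ is symmetric and tends strongly to the identity on $L^3$, we also have $W_j\wto V$. Hence $h_{W_j}\to h_V$.

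Set $z_j=\varphi_j-\varphi$. The functions $|z_j|^3$ are bounded in $L^2$ and tend to zero almost everywhere, so they tend to zero weakly in $L^2$. Pairing them with $|\varphi|^3$ shows that $\varphi z_j\to0$ in $L^3$. Using this, together with \eqref{aubin} for $h_V$, we get
\begin{align*}
Q_{h_{W_j}}(\varphi_j)&\ge Q_{h_V}(\varphi)+\sigma(S^3)\|z_j\|_{L^6}^2-o(1),\\
\int_MW_j\varphi_j^2\,d\mu&\ge\int_MV\varphi^2\,d\mu-o(1),\\
\int_MV_j\varphi_j^2\,d\mu&\le\int_MV\varphi^2\,d\mu+\Lambda\|z_j\|_{L^6}^2+o(1).
\end{align*}
Substituting into \eqref{key} yields
\[
\frac34\Big(Q_{h_V}(\varphi)-\int_MV\varphi^2\,d\mu\Big)+\Big(\frac34\sigma(S^3)-\Lambda\Big)\|z_j\|_{L^6}^2\le o(1).
\]
By \eqref{contrary} and \eqref{gap}, this forces both $\varphi=0$ and $\|z_j\|_{L^6}\to0$. That contradicts $\|\varphi_j\|_{L^6}=1$.
\end{proof}

\begin{prop}\label{bound}
We have $Y(M,[h])\le\Lambda$, with equality if $[h]$ is round.
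\end{prop}

\begin{proof}
Theorem \ref{test} with $h_V\equiv h$ gives $\varphi\ne0$ with $Q_h(\varphi)\le\int_MV\varphi^2\,d\mu\le\Lambda\|\varphi\|_{L^6}^2$.

If $h$ has constant curvature $1$, then its universal cover is the unit sphere. Lifting a function multiplies its Yamabe quotient by $p^{2/3}$, so the sharp Sobolev inequality on the sphere gives $Y(M,[h])\ge\Lambda$.
\end{proof}

\section{Rigidity}

The next proposition completes the proof of Theorem \ref{main}.

\begin{prop}
If $Y(M,[h])=\Lambda$, then $[h]$ is round.
\end{prop}

\begin{proof}
Let $\mc U$ be the set of $u\ge0$ in $H^1(M)$ with $\|u\|_{L^6}=1$ and $Q_h(u)=\Lambda$. Since $\Lambda<\sigma(S^3)$, every nonnegative minimizing sequence of unit $L^6$ norm subconverges in $H^1$ to an element of $\mc U$. This is the standard consequence of \eqref{aubin} and the Brezis-Lieb lemma \cite{BL,Lions}. In particular, $\mc U$ is nonempty and compact in $H^1$. Its elements are smooth and positive \cite{LP}. An Einstein metric in dimension three has constant curvature, so it suffices to show that $u^4h$ is Einstein for some $u\in\mc U$. Suppose not.

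\medskip\noindent{\bf Step 1.} {\it A variation which raises the energy of each minimizer.}
For a smooth, trace-free, $h$-self-adjoint endomorphism field $k$, the metric $h^k=h(e^k\,\cdot,\cdot)$ has volume form $\mu$. Define
\[
\dot Q(k,\varphi)=\frac d{d\eps}\Big|_{\eps=0}Q_{h^{\eps k}}(\varphi).
\]
This is linear in $k$ and continuous in $\varphi\in H^1$. For $u\in\mc U$, the number $Q_{h^{\eps k}}(u)$ is the total scalar curvature of $u^4h^{\eps k}$. Viewing the Ricci tensor as an endomorphism, we therefore have
\[
\dot Q(k,u)=-\int_M\tr(k\circ\Ric_{u^4h})\,dv_{u^4h},
\]
which is nonzero for some $k$. By compactness there are $k_1,\dots,k_N$ such that $\sum_i\dot Q(k_i,u)^2>0$ for all $u\in\mc U$.

The map $u\mapsto\Lambda u^4$ is a continuous injection of the compact set $\mc U$ into $\mc V$. By the Tietze extension theorem, there are continuous functions $b_i$ on $\mc V$ with $b_i(\Lambda u^4)=\dot Q(k_i,u)$. Then $k_V=\sum_ib_i(V)k_i$ satisfies
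\begin{equation}\label{raise}
\dot Q(k_{\Lambda u^4},u)>0\qquad\text{for all }u\in\mc U .
\end{equation}

\medskip\noindent{\bf Step 2.} {\it The contradiction.}
For $\eps>0$, apply Theorem \ref{test} to the family $h_V=h^{\eps k_V}$. We obtain $V_\eps$ and $\varphi_\eps$, and we may assume that $\varphi_\eps\ge0$ and $\|\varphi_\eps\|_{L^6}=1$. The functions $\varphi_\eps$ are bounded in $H^1$ as $\eps\to0$, so Taylor expansion gives
\[
Q_h(\varphi_\eps)+\eps\dot Q(k_{V_\eps},\varphi_\eps)+O(\eps^2)\le\int_MV_\eps\varphi_\eps^2\,d\mu\le\Lambda\le Q_h(\varphi_\eps).
\]
It follows that
\[
Q_h(\varphi_\eps)\to\Lambda,\qquad\int_MV_\eps\varphi_\eps^2\,d\mu\to\Lambda,\qquad\dot Q(k_{V_\eps},\varphi_\eps)\le O(\eps).
\]
Along a subsequence, $\varphi_\eps\to u\in\mc U$ in $H^1$ and $V_\eps\wto V$ in $\mc V$. Then $\int_MVu^2\,d\mu=\Lambda$, and the case of equality in H\"older's inequality gives $V=\Lambda u^4$. Passing to the limit, we find $\dot Q(k_{\Lambda u^4},u)\le0$. This contradicts \eqref{raise}.
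\end{proof}

\end{document}
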